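\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{algo}{Algorithm}
\newcommand{\FF}{\mathbb F}
\renewcommand{\SS}{\mathbb S}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\fcost}{\mathrm{fcost}}
\newcommand{\gain}{\mathrm{gain}}
\newcommand{\loss}{\mathrm{loss}}
\newcommand{\pos}[1]{\left[#1\right]^+}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{A $1.56$-Approximation for Euclidean $k$-Median:\\ The Power of Client-Chosen Backups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

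\begin{abstract}
Buhai et al.\ recently gave a $1.95$-approximation for metric $k$-median, and a concurrent manuscript of OpenAI reached the hardness threshold $1+2/e\approx1.736$ up to an additive $\eps$. A smaller constant must therefore depend on the geometry of the input. Even in Euclidean space, the best known ratio has been $1.71955$.

We give a randomized polynomial-time $1.56$-approximation for Euclidean $k$-median in arbitrary dimension, both with prescribed facilities and with unrestricted centers. For a general metric of Euclidean distortion $c$, this improves the guarantee to $\min\{1+2/e+\eps,\,1.56c\}$.

The algorithm rounds the standard relaxation iteratively. In earlier algorithms of this kind, a fractional facility is closed when a facility near it opens. We instead let its clients choose which openings close it. This replaces the triangle inequality by an average over the clients, which in Euclidean space is much smaller.
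\end{abstract}

\section{Introduction}

An instance of metric $k$-median consists of a set $D$ of $n$ clients, a set $\FF$ of facilities, a metric $d$ on $D\cup\FF$, and an integer $k\ge1$. One has to open a set $\SS\subseteq\FF$ of at most $k$ facilities so that
\[
\cost(\SS):=\sum_{j\in D}d(j,\SS)
\]
is as small as possible. We write $\opt$ for the minimum. It is NP-hard to approximate $\opt$ within any constant below $1+2/e$~\cite{JMS,OAI}.

The primal-dual method~\cite{JV,JMS}, local search~\cite{AGK} and pseudo-approximation~\cite{LS} gave a long sequence of improvements. The ratio $2+\eps$ was reached by Cohen-Addad et al.~\cite{CGLSS} with a greedy algorithm, and again by Byrka et al.~\cite{BGHa} with iterative rounding. Buhai et al.~\cite{BCFa,BCFb} then changed the bids of the greedy algorithm and obtained a randomized $1.95$-approximation. Concurrently, OpenAI~\cite{OAI} refined iterative rounding to obtain $1+2/e+\eps$.

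This settles the worst case over all metrics, so a better constant has to use some property of the instance. The most studied case is that of points in a Euclidean space whose dimension is part of the input. Here the specialized ratios $2.633$~\cite{ANSW} and $2.406$~\cite{CEMN} were overtaken by the general algorithms. The current record is $1.71955$, due to Byrka et al.~\cite{BGHb}, which is less than $0.02$ below the general threshold. We show that Euclidean geometry gives about ten times as much.

\subsection{Our Contribution}

The \emph{distortion} of an instance is the least $c\ge1$ for which some map $\pi$ from $D\cup\FF$ to a Euclidean space satisfies
\[
d(j,i)\le\norm{\pi(j)-\pi(i)}\le c\cdot d(j,i)\qquad\text{for all }j\in D,\ i\in\FF .
\]
Only distances between a client and a facility are constrained. Our algorithms always open at most $k$ centers, and their cost bounds hold with high probability.

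\begin{theorem}\label{thm:general}
For every $\eps>0$ there is a randomized polynomial-time algorithm for metric $k$-median whose approximation ratio on instances of distortion $c$ is at most $\min\{1+2/e+\eps,\ 1.56c\}$.
\end{theorem}

The first term is the result of~\cite{OAI}. Our contribution is the second term, which is the smaller one whenever $c\le1.11$. It comes from the following theorem.

\begin{theorem}\label{thm:euclid}
There is a randomized polynomial-time $1.56$-approximation algorithm for $k$-median in Euclidean spaces of arbitrary dimension. This holds for a prescribed set of facilities, and also when centers may be placed anywhere.
\end{theorem}

We use the three-step framework of~\cite{BGHa,BGHb,OAI}.
\begin{enumerate}
\item[(i)] Turn an optimal fractional solution into \emph{tokens}, each representing a $1/\Delta$ fraction of a facility, where $\Delta$ is a constant.
\item[(ii)] Give every token $\Delta$ tokens as its \emph{backups}. Open a random token, delete the tokens that it backs up, and repeat. A small bias in the choice keeps the number of centers at $k+O(1)$.
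\item[(iii)] Remove the surplus centers with the reduction of Li and Svensson~\cite{LS}.
\end{enumerate}
Steps (i) and (iii) lose an arbitrarily small factor, and we use them as black boxes. We improve step~(ii).

\begin{theorem}[See Theorem~\ref{thm:pseudo} for the full version]
For every $\eps>0$, one can find in randomized polynomial time $k+O_\eps(1)$ centers of cost at most $(14/9+\eps)\cdot\opt$ for any Euclidean instance.
\end{theorem}

The new ingredient is the choice of backups. In~\cite{BGHa,BGHb,OAI}, the backups of a token $u$ are determined by their distance from $u$, and each client is analyzed separately. We take each backup to be the available token nearest to a weighted centroid of the clients of $u$. One client may then get a poor backup, but the clients of $u$ do well in total. A selection lemma turns this statement about the total into a separate charge for each client. We then bound the charges with one positive semidefinite kernel and an inequality in one variable.

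\begin{remark}
Our ratio is not known to be optimal. With prescribed facilities, Euclidean $k$-median is NP-hard to approximate within $1.07$, and within any constant below $1+(\sqrt3-1)/e\approx1.27$ under the Johnson Coverage Hypothesis~\cite{CKL}. An algorithm matching the latter bound is the natural goal. We do not achieve it.
\end{remark}

\subsection{Further Related Work}

\paragraph{Iterative rounding.}
The open-and-delete process and the client potential that we use are due to Byrka et al.~\cite{BGHa}. We control the number of centers as in~\cite{BGHb}: large deletions are split, moves that reduce the total opening are favored, and an exponential supermartingale bounds the surplus. The Euclidean analysis of~\cite{BGHb} also certifies a sum over pairs with positive semidefinite kernels, though for a different inequality. Hajiaghayi, Mahdian and Mirrokni~\cite{HMM} develop the method of~\cite{OAI} for facility location.

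\paragraph{General bids.}
Buhai et al.~\cite{BCFa} use bids of the form $\pos{\alpha-\gamma d}$ in the greedy algorithm. The potential of~\cite{BGHa} can be written with bids of this form, and we adopt that notation.

\paragraph{Averaging in Euclidean space.}
Our selection lemma is close in spirit to Ball's observation that Hilbert space has Markov type~$2$~\cite{Ball}. Passing from distances to squared distances by reweighting goes back to Weiszfeld~\cite{Wei}. For Euclidean $k$-means, Anand et al.~\cite{ACC} exploit the geometry through a spectral analysis of dual fitting.

\subsection{Outline}

Section~\ref{sec:prelim} states the results that we import. Section~\ref{sec:backups} describes how backups are chosen. Section~\ref{sec:guarantee} shows that the gains from opening tokens pay for the losses from deleting them. Section~\ref{sec:kmedian} gives the rounding algorithm and proves the main theorems. The geometric inequality used in Section~\ref{sec:guarantee} is proved in Section~\ref{sec:inequality}.

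\section{Preliminaries}\label{sec:prelim}

We write $\pos{x}=\max\{x,0\}$ and fix the constants
\[
\rho=\frac{14}{9},\qquad a=0.17 .
\]
The accuracy $\eta\in(0,1)$ is a small rational constant. Unless stated otherwise, clients and facilities are points with rational coordinates and $d(x,y)=\norm{x-y}$.

\paragraph{Normalization.}
Instances with $\opt=0$ are easy to recognize and solve. Otherwise $\opt$ is at least the smallest positive client--facility distance $d_{\min}$. Append a coordinate that equals $0$ for facilities and $\sigma$ for clients, where $0<\sigma\le\eta d_{\min}/n$ is rational. This raises the cost of every solution by at most $\eta\cdot\opt$. We may therefore assume that all client--facility distances are at least $\sigma>0$.

The two theorems below concern rational metrics. We apply them to the metric given by $d'(x,y)=\eta\sigma(\lfloor d(x,y)/(\eta\sigma)\rfloor+1)$ for $x\ne y$. On client--facility pairs we have $d\le d'\le(1+\eta)d$, so each passage between $d$ and $d'$ costs a factor of at most $1+\eta$.

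\paragraph{Tokens.}
A \emph{token} is a labeled copy of a facility, and opening a token means opening that facility. Given an integer $\Delta$ and a set $U$ of at least $\Delta$ tokens, let $N_j$ consist of the $\Delta$ tokens nearest to client $j$, with ties broken arbitrarily. The fractional cost of $U$ is
\[
\fcost(U):=\frac1\Delta\sum_{j\in D}\sum_{u\in N_j}d(j,u).
\]

\begin{theorem}[{\cite[Section 3]{OAI}}]\label{thm:tokens}
For every $\eta>0$ there are an integer $\Delta$ and a randomized algorithm with expected polynomial running time that, given a rational metric $k$-median instance, outputs a set $U$ of tokens with $\Delta\le|U|\le\Delta k+3$ and $\E[\fcost(U)]\le(1+\eta)\opt$.
\end{theorem}

This is the preparation theorem of~\cite{OAI}, applied to an optimal solution of the standard relaxation, with each resulting opening $\tilde y_i$ written as $\Delta\tilde y_i$ tokens. A similar result appears in~\cite{BGHb}.

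\begin{theorem}[Li and Svensson~\cite{LS}]\label{thm:ls}
Let $\alpha>1$, $C$ and $\eta>0$ be constants. Suppose that an algorithm $\mathcal A$ finds at most $k+C$ centers of cost at most $\alpha\cdot\opt$. Then at most $k$ centers of cost at most $(\alpha+\eta)\opt$ can be found in polynomial time with polynomially many calls to $\mathcal A$. Every call is on an instance obtained from the input by deleting facilities.
\end{theorem}

Deleting facilities keeps an instance Euclidean, so this reduction is available to us.

\section{Client-Chosen Backups}\label{sec:backups}

A \emph{state} of the rounding consists of a nonempty set $\SS$ of open facilities and a set $U$ of tokens that have not been deleted. The sets $N_j$ are computed once, from the initial tokens. In any state we put
\[
b_j:=d(j,\SS),\qquad T_j:=\{u\in N_j\cap U:\ \rho\, d(j,u)<b_j\}.
\]
Thus $|T_j|\le\Delta$, and $T_j$ can only shrink when facilities are opened or tokens are deleted. We call $j$ a \emph{client of} $u$ if $u\in T_j$.

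\subsection{Motivation for Client-Chosen Backups}

This subsection is informal. Suppose that $j$ is the origin and $T_j$ consists of $\Delta$ orthonormal vectors. If the backups of $u\in T_j$ are the tokens nearest to $u$, then they lie within distance $\sqrt2$ of $u$. Such a backup may lie directly behind $u$, at distance $1+\sqrt2$ from $j$. The potential of~\cite{BGHa} charges $j$ the average of the direct distance and the backup distance, which is about $1.707$.

A backup cannot, however, lie directly behind $u$ for clients in many different directions. If instead all clients of $u$ lie in the same direction, then their own tokens are better backups. In both cases it is natural to look for a backup near the centroid of the clients. In this example, Lemma~\ref{lem:selection} below replaces the backup distance $1+\sqrt2\approx2.41$ by a charge of $\sqrt{41/12}\approx1.85$.

\subsection{The Selection Rule and Its Properties}

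\begin{definition}[Charges]
For a client $j$ and tokens $u,w$, let
\[
Q_j(u,w):=\norm{w-j}^2+\frac1{12}\norm{5(u-j)-2(w-j)}^2 .
\]
For $d>0$ and $q>0$, let
\begin{equation}\label{eq:psi}
\psi_d(q):=\min_{0<\lambda\le a/d}\Bigl(\lambda q+\frac1{4\lambda}\Bigr)-\rho d .
\end{equation}
\end{definition}

The minimum in~\eqref{eq:psi} is attained at $\lambda=\min\{a/d,\,1/(2\sqrt q)\}$. The function $\psi_d$ is nondecreasing, and the inequality of arithmetic and geometric means gives
\begin{equation}\label{eq:majorant}
\psi_d(t^2)\ge t-\rho d\qquad\text{for all }t>0 .
\end{equation}

\begin{algo}[Backups of a token $u$]\label{alg:backups}
The input is a state with $|U|\ge\Delta$, positive client weights $\omega_j$, and a token $u\in U$. Set $v_1=u$. For $r=2,\dots,\Delta$ do the following.
\begin{enumerate}
\item Call the tokens of $U\setminus\{v_1,\dots,v_{r-1}\}$ \emph{available}. Let $A_r$ be the set of clients $j$ of $u$ with $|T_j|\ge r$. If $A_r=\emptyset$, let $v_r$ be any available token and go to the next round.
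\item Each $j\in A_r$ \emph{offers} an available token $w_j\in T_j$ that minimizes $Q_j(u,w_j)$, and sets
\[
\lambda_j=\min\Bigl\{\frac a{d(j,u)},\ \frac1{2\sqrt{Q_j(u,w_j)}}\Bigr\}.
\]
\item Let $z$ be the centroid of $A_r$ with weights $\omega_j\lambda_j$. Let $v_r$ be an available token nearest to $z$.
\end{enumerate}
Output $G(u)=\{v_1,\dots,v_\Delta\}$.
\end{algo}

The offers exist because $|T_j|\ge r$. The set $G(u)$ has exactly $\Delta$ elements and contains $u$.

\begin{lemma}[Selection]\label{lem:selection}
In every round with $A_r\neq\emptyset$,
\[
\sum_{j\in A_r}\omega_j\lambda_j\norm{j-v_r}^2\le\sum_{j\in A_r}\omega_j\lambda_j\,Q_j(u,w_j).
\]
\end{lemma}

\begin{proof}
Draw $j\in A_r$ with probability proportional to $\omega_j\lambda_j$. Put $p=j-u$ and $q=w_j-u$, and let $\bar p$ and $\bar q$ be their means, so that $z=u+\bar p$. Every offer is available, hence $\norm{v_r-z}\le\norm{w_j-z}$ for all $j\in A_r$. Therefore
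\begin{align*}
\E\norm{j-v_r}^2&=\E\norm{j-z}^2+\norm{z-v_r}^2\\
&\le\E\norm{p-\bar p}^2+\E\norm{q-\bar p}^2
=\E\norm p^2+\E\norm q^2-2\langle\bar p,\bar q\rangle .
\end{align*}
For all vectors $x,y$ we have $\frac1{12}\norm{3x-2y}^2=\frac1{12}\norm{3x+2y}^2-2\langle x,y\rangle$. With Jensen's inequality, this gives
\[
-2\langle\bar p,\bar q\rangle\le\tfrac1{12}\norm{3\bar p-2\bar q}^2\le\tfrac1{12}\E\norm{3p-2q}^2 .
\]
By the same identity,
\[
\norm p^2+\norm q^2+\tfrac1{12}\norm{3p-2q}^2=\norm{p-q}^2+\tfrac1{12}\norm{3p+2q}^2=Q_j(u,w_j).\qedhere
\]
\end{proof}

Summing over the rounds gives a bound that no longer refers to the choices of the algorithm.

\begin{lemma}\label{lem:rounds}
Let $v_1(u),\dots,v_\Delta(u)$ be the backups of $u$ in the order of their selection. Then
\[
\sum_{j:\,u\in T_j}\omega_j\sum_{r=1}^{|T_j|}\psi_{d(j,u)}\bigl(d(j,v_r(u))^2\bigr)
\le\sum_{j:\,u\in T_j}\omega_j\sum_{w\in T_j}\psi_{d(j,u)}\bigl(Q_j(u,w)\bigr).
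\]
\end{lemma}

\begin{proof}
Since $d(j,u)^2\le Q_j(u,u)$, each term with $r=1$ is at most the corresponding term with $w=u$.

Now fix $r\ge2$. For $j\in A_r$, the value $\lambda_j$ is feasible in~\eqref{eq:psi} with $d=d(j,u)$, and it is optimal for $q=Q_j(u,w_j)$. Hence
\[
\psi_{d(j,u)}\bigl(d(j,v_r)^2\bigr)-\psi_{d(j,u)}\bigl(Q_j(u,w_j)\bigr)\le\lambda_j\bigl(d(j,v_r)^2-Q_j(u,w_j)\bigr).
\]
By Lemma~\ref{lem:selection}, the sum of the right-hand sides with weights $\omega_j$ is nonpositive.

In round $r$, at most $r-2$ tokens of $T_j\setminus\{u\}$ are unavailable. So $Q_j(u,w_j)$ is at most the $(r-1)$-st smallest of the values $Q_j(u,w)$ with $w\in T_j\setminus\{u\}$. Client $j$ takes part in rounds $2,\dots,|T_j|$, so each of these values is used exactly once. The lemma follows because $\psi_{d(j,u)}$ is nondecreasing.
\end{proof}

\section{Approximation Guarantees}\label{sec:guarantee}

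Let $\beta(b,d)=\pos{b-\rho d}$. The \emph{potential} of client $j$ is $\Delta$ times its current connection cost, less its bids for the remaining tokens of $N_j$:
\begin{equation}\label{eq:potential}
\Phi_j:=\Delta b_j-\sum_{u\in N_j\cap U}\beta\bigl(b_j,d(j,u)\bigr)
=(\Delta-|T_j|)\,b_j+\rho\sum_{u\in T_j}d(j,u).
\end{equation}
For tokens $u,v\in U$ define
\begin{align*}
\gain_j(v)&:=(\Delta-|T_j|)\pos{b_j-d(j,v)}+\sum_{w\in T_j}\pos{\rho\, d(j,w)-d(j,v)},\\
\loss_j(u,v)&:=\begin{cases}\beta\bigl(\min\{b_j,d(j,v)\},\,d(j,u)\bigr)&\text{if }u\in T_j,\\ 0&\text{otherwise.}\end{cases}
\end{align*}
Opening $v$ replaces $b_j$ by $b'=\min\{b_j,d(j,v)\}$. The potential becomes
\[
(\Delta-|T_j|)b'+\sum_{w\in T_j}\min\{b',\rho\, d(j,w)\}=\Phi_j-\gain_j(v),
\]
which is nonnegative. Deleting a token $u$ then removes its bid, which is $\loss_j(u,v)$. So if we open $v$ and delete a set $K\subseteq U$, the new potential is
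\begin{equation}\label{eq:update}
\Phi_j'=\bigl(\Phi_j-\gain_j(v)\bigr)+\sum_{u\in K}\loss_j(u,v).
\end{equation}

The comparison of gains and losses reduces to a statement about the tokens of a single client, which we place at the origin.

\begin{definition}[Excess]
For nonzero vectors $u,w$, let $Q(u,w)=\norm w^2+\frac1{12}\norm{5u-2w}^2$ and
\[
e(u,w):=\psi_{\norm u}\bigl(Q(u,w)\bigr)+\pos{-\psi_{\norm u}\bigl(\norm w^2\bigr)}-\pos{\rho\norm u-\norm w}.
\]
\end{definition}

\begin{theorem}\label{thm:excess}
Every finite family $T$ of nonzero vectors in a Euclidean space satisfies
\[
\sum_{u,w\in T}e(u,w)\le-0.003\sum_{u,w\in T}\max\{\norm u,\norm w\},
\]
where the sums run over all ordered pairs, including those with $u=w$.
\end{theorem}

The proof is deferred to Section~\ref{sec:inequality}. We first derive the guarantee for the backups.

\begin{theorem}\label{thm:balance}
In any state with $|U|\ge\Delta$ and for any positive weights $\omega_j$, the backups computed by Algorithm~\ref{alg:backups} satisfy
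\[
\sum_{j\in D}\omega_j\sum_{u\in U}\sum_{v\in G(u)}\loss_j(u,v)\le\sum_{j\in D}\omega_j\sum_{v\in U}\gain_j(v).
\]
\end{theorem}

\begin{proof}
Fix a client $j$ and write $T=T_j$, $b=b_j$ and $d_v=d(j,v)$. Its total gain satisfies
\begin{equation}\label{eq:gains}
\sum_{v\in U}\gain_j(v)\ge(\Delta-|T|)\sum_{u\in T}(b-d_u)+\sum_{u\in T}\sum_{v\in U\setminus T}\pos{\rho d_u-d_v}+\sum_{u,w\in T}\pos{\rho d_u-d_w}.
\end{equation}
We bound $\loss_j(u,v)$ for $u\in T$ and $v=v_r(u)$ in three cases.

\smallskip\noindent\textbf{Case 1: $r>|T|$.}
The loss is at most $b-\rho d_u\le b-d_u$. For each $u$ there are $\Delta-|T|$ such rounds, so the first sum in~\eqref{eq:gains} pays for all these losses.

\smallskip\noindent\textbf{Case 2: $r\le|T|$ and $v\notin T$.}
By~\eqref{eq:majorant}, the loss is at most
\[
\pos{d_v-\rho d_u}=d_v-\rho d_u+\pos{\rho d_u-d_v}\le\psi_{d_u}(d_v^2)+\pos{\rho d_u-d_v}.
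\]
The backups of $u$ are distinct, so the second sum in~\eqref{eq:gains} pays for the last term.

\smallskip\noindent\textbf{Case 3: $r\le|T|$ and $v\in T$.}
By~\eqref{eq:majorant}, the loss is at most
\[
\pos{\psi_{d_u}(d_v^2)}=\psi_{d_u}(d_v^2)+\pos{-\psi_{d_u}(d_v^2)}.
\]
Again each pair $(u,v)$ occurs at most once.

\smallskip
The total loss of $j$ minus its total gain is therefore at most
\[
\sum_{u\in T}\sum_{r=1}^{|T|}\psi_{d_u}\bigl(d_{v_r(u)}^2\bigr)+\sum_{u,w\in T}\Bigl(\pos{-\psi_{d_u}(d_w^2)}-\pos{\rho d_u-d_w}\Bigr).
\]
Multiply by $\omega_j$, sum over $j$, and apply Lemma~\ref{lem:rounds} to every token $u$. The result is at most
\[
\sum_{j\in D}\omega_j\sum_{u,w\in T_j}e(u-j,w-j),
\]
which is nonpositive by Theorem~\ref{thm:excess}.
\end{proof}

\begin{remark}[Rational arithmetic]\label{rem:precision}
The only irrational numbers that Algorithm~\ref{alg:backups} needs are the $\lambda_j$, since distances can be compared through their squares. Replace each $\lambda_j$ by a rational number in $[(1-10^{-4})\lambda_j,\lambda_j]$. Lemma~\ref{lem:selection} holds for any positive $\lambda_j$. In Lemma~\ref{lem:rounds}, each term on the right grows by at most $2\cdot10^{-4}$ times $\psi_{d(j,u)}(Q_j(u,w))+\rho\,d(j,u)$. Let $M=\max\{d(j,u),d(j,w)\}$. Then $Q_j(u,w)\le\frac{61}{12}M^2$, and taking $\lambda=a/M$ in~\eqref{eq:psi} bounds the growth by $0.0005M$. The slack in Theorem~\ref{thm:excess} absorbs this, so Theorem~\ref{thm:balance} remains true.
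\end{remark}

\section{$k$-Median Algorithm Opening $k+O(1)$ Centers}\label{sec:kmedian}

Given $\eta$ and $\Delta$, choose $\kappa\in(0,1]$ such that $1/\kappa$ is an integer and $(1+\kappa)^\Delta\le1+\eta$. Let $L=2\Delta+4\Delta/\kappa$, which is an even integer.

\begin{algo}[Biased rounding]\label{alg:round}
The input is a set $U_0$ of at least $\Delta$ tokens. Start with $U=U_0$, and let $\SS$ consist of one arbitrary facility. While $|U|\ge\Delta$, do the following.
\begin{enumerate}
\item Run Algorithm~\ref{alg:backups} for every $u\in U$, with weights $\omega_j=(1+\kappa)^{|T_j|}$.
\item For each $v\in U$ let $K(v)=\{u\in U:v\in G(u)\}$. If $|K(v)|\le L$, create the \emph{move} $(v,K(v))$. Otherwise partition $K(v)$ into sets $K$ with $L/2\le|K|\le L$, and create a move $(v,K)$ for each part.
\item Give a move $(v,K)$ the \emph{rate} $1+\kappa$ if $|K|>\Delta$, and the rate $1$ otherwise. Choose a move $(v,K)$ with probability proportional to its rate. Open $v$ and delete $K$ from $U$.
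\end{enumerate}
Finally, open all remaining tokens and output the set $\SS^\star$ of open facilities.
\end{algo}

Since $v\in K(v)$, every move deletes at least one token. Hence there are at most $|U_0|$ iterations, and by Remark~\ref{rem:precision} each takes polynomial time.

\subsection{Algorithm Cost}

\begin{lemma}\label{lem:cost}
$\E[\cost(\SS^\star)]\le(1+\eta)\rho\cdot\fcost(U_0)$.
\end{lemma}

\begin{proof}
We show that $\Phi=\sum_j\omega_j\Phi_j$ is a supermartingale. Consider a move $(v,K)$, and let primes denote values after the move. We always have $\omega_j'\le\omega_j$. If $j$ suffers a positive loss, then $K$ meets $T_j$, and so $\omega'_j\le\omega_j/(1+\kappa)$. Both summands in~\eqref{eq:update} are nonnegative, hence
\[
\omega_j'\Phi_j'-\omega_j\Phi_j\le-\omega_j\gain_j(v)+\frac{\omega_j}{1+\kappa}\sum_{u\in K}\loss_j(u,v).
\]
Multiply by the rate of the move, which lies in $[1,1+\kappa]$, and sum over all clients and moves. Every $v\in U$ belongs to at least one move. Every pair $(u,v)$ with $v\in G(u)$ belongs to exactly one. The sum is therefore at most the left side minus the right side of the inequality in Theorem~\ref{thm:balance}, so it is nonpositive.

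Initially $\Phi_j=\sum_{u\in N_j}\min\{b_j,\rho\,d(j,u)\}$ and $\omega_j\le1+\eta$. Thus $\Phi\le(1+\eta)\rho\Delta\cdot\fcost(U_0)$. When the loop ends, all tokens of $T_j$ are opened. Then~\eqref{eq:potential} gives $\Delta\cdot d(j,\SS^\star)\le\Phi_j\le\omega_j\Phi_j$, where the potential is taken at the end of the loop. Taking expectations proves the lemma.
\end{proof}

\subsection{Number of Centers}

\begin{lemma}\label{lem:count}
Let $\varphi=\kappa/(8L)$. With probability at least $1-\eta/4$,
\[
|\SS^\star|\le\frac{|U_0|}\Delta+\frac{\ln(4/\eta)}{\varphi\Delta}+\Delta .
\]
\end{lemma}

\begin{proof}
Let $X$ be $|U|$ plus $\Delta$ times the number of iterations performed so far. Fix an iteration. A move $m=(v,K)$ changes $X$ by $x_m=\Delta-|K|$, and $|x_m|\le L$. Let $\nu_m$ be its rate, and put $R=\sum_m\pos{-x_m}$.

Let $h$ be the number of moves that come from partitioned sets. Since $\sum_v|K(v)|=\Delta|U|$ and there are at most $|U|+h$ moves, we have $\sum_mx_m\le\Delta h$. Each of those $h$ moves has $-x_m\ge L/2-\Delta=2\Delta/\kappa$. Hence $\sum_mx_m\le\kappa R/2$, and
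\[
\sum_m\nu_mx_m=\sum_mx_m-\kappa R\le-\frac{\kappa R}2,
\qquad
\sum_m\nu_m|x_m|=\sum_mx_m+(2+\kappa)R\le4R .
\]
Using $\exp(y)\le1+y+y^2$ for $|y|\le1$, we get
\[
\sum_m\nu_m\bigl(\exp(\varphi x_m)-1\bigr)\le-\frac{\varphi\kappa R}2+4\varphi^2LR=0 .
\]
So $\exp(\varphi X)$ is a supermartingale. By Markov's inequality, the final value of $X$ is at most $|U_0|+\ln(4/\eta)/\varphi$ with probability at least $1-\eta/4$. The loop opens at most $X/\Delta$ facilities. One more is opened before the loop and at most $\Delta-1$ after it.
\end{proof}

\begin{theorem}\label{thm:pseudo}
For every $\eps>0$ there is a constant $C$ with the following property. Given a Euclidean instance and $\delta\in(0,1)$, one can compute at most $k+C$ centers whose cost is at most $(14/9+\eps)\opt$ with probability at least $1-\delta$. The running time is polynomial in the input size and $\log(1/\delta)$.
\end{theorem}

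\begin{proof}
A \emph{trial} applies Theorem~\ref{thm:tokens} and then Algorithm~\ref{alg:round}. By Lemma~\ref{lem:cost} and the normalization in Section~\ref{sec:prelim}, its expected cost is at most $B=(1+\eta)^4\rho\cdot\opt$. By Markov's inequality, its cost is at most $(1+\eta)B$ with probability at least $\eta/2$. Since $|U_0|\le\Delta k+3$, Lemma~\ref{lem:count} gives a constant $C$ such that it opens more than $k+C$ centers with probability at most $\eta/4$. Abort the trial once it exceeds $8/\eta$ times the bound on its expected running time.

A trial then finishes and meets both bounds with probability at least $\eta/8$. Run $O(\log(1/\delta)/\eta)$ trials and return the cheapest output with at most $k+C$ centers, or a single facility if there is none. It remains to choose $\eta$ so that $(1+\eta)^5\rho\le\rho+\eps$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:general} and~\ref{thm:euclid}}

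For unrestricted centers we need a polynomial set of candidates. Such sets are well known, and we include a short construction based on the sampling argument of Inaba, Katoh and Imai~\cite{IKI}.

\begin{lemma}\label{lem:candidates}
Let $P$ be a nonempty set of clients, let $\mu$ minimize $f(x)=\sum_{j\in P}\norm{j-x}$, and let $\ell\ge1$ be an integer. Some average $x$ of $\ell$ points of $P$, with repetitions allowed, satisfies $f(x)\le(1+\frac1{2\ell})f(\mu)$.
\end{lemma}

\begin{proof}
This is clear if $\mu\in P$. Otherwise let $d_j=\norm{j-\mu}$ and $W=\sum_j1/d_j$. Optimality of $\mu$ gives $\sum_j(j-\mu)/d_j=0$. So for every $x$,
\[
f(x)\le\sum_{j\in P}\Bigl(\frac{\norm{j-x}^2}{2d_j}+\frac{d_j}2\Bigr)=f(\mu)+\frac W2\norm{x-\mu}^2 .
\]
Let $x$ be the average of $\ell$ independent samples, where $j$ is drawn with probability $1/(Wd_j)$. Each sample has mean $\mu$, and therefore $\E\norm{x-\mu}^2=f(\mu)/(W\ell)$.
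\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:euclid}]
Use Theorem~\ref{thm:pseudo} as the algorithm $\mathcal A$ in Theorem~\ref{thm:ls}. Choose $\delta$ small enough that all of the polynomially many calls succeed with high probability. For every fixed $\eps>0$, this gives a $(14/9+\eps)$-approximation with prescribed facilities.

For unrestricted centers, take as facilities the at most $n^\ell$ averages of $\ell$ clients, where $\ell$ is a large constant. By Lemma~\ref{lem:candidates}, applied to each optimal cluster, this raises the optimum by a factor of at most $1+1/(2\ell)$. The theorem follows because $14/9<1.56$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
After squaring, the constraints that define the distortion are linear in $c^2$ and in the Gram matrix of the points $\pi(x)$. As in~\cite{LLR}, semidefinite programming therefore finds a map with rational coordinates and distortion at most $(1+\eta)c$ in polynomial time. A $(14/9+\eta)$-approximate solution of the embedded instance costs at most $(14/9+\eta)(1+\eta)c\cdot\opt$ in the original metric. For small $\eta$ this is at most $1.56c\cdot\opt$.

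We also run the deterministic polynomial-time $(1+2/e+\eps)$-approximation of~\cite{OAI} and return the cheaper solution.
\end{proof}

\section{Upper Bound on the Total Excess}\label{sec:inequality}

It remains to prove Theorem~\ref{thm:excess}. We bound $e(u,w)+e(w,u)$ by two terms. The first depends only on the two lengths and is negative. The second is a multiple of $\langle u,w\rangle$, and its sum over all pairs is nonpositive.

Put $g=0.185$ and $s_0=1/\rho=9/14$. For $s\in[0,1]$ define
\begin{align*}
\lambda(s)&:=\begin{cases}a\rho+g(s_0-s)&\text{if }s\le s_0,\\ a/s&\text{if }s\ge s_0,\end{cases}\\
P(s)&:=\frac{a(5-2s)^2+\lambda(s)(5s-2)^2}{12}+\frac53\,g\,s(3-s),\\
B_1(s)&:=\pos{as^2+\frac1{4a}-\rho},\qquad
B_2(s):=\pos{\lambda(s)+\frac1{4\lambda(s)}-\rho s},\\
H(s)&:=\rho-s+\pos{\rho s-1},\\
F(s)&:=P(s)+B_1(s)+B_2(s)-H(s).
\end{align*}
We need two properties of $\lambda$, valid on all of $[0,1]$:
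\begin{equation}\label{eq:lambda}
s\lambda(s)\le a,\qquad a+\lambda(s)\le g(3-s).
\end{equation}
For the first, $s\lambda(s)$ equals $a$ on $[s_0,1]$, and on $[0,s_0]$ its derivative is at least $a\rho-gs_0>0$. For the second, the difference $a+\lambda(s)-g(3-s)$ is constant on $[0,s_0]$ and convex on $[s_0,1]$. It is less than $-0.001$ at $s_0$ and equals $-0.03$ at $1$.

\subsection{Reduction to One Variable}

\begin{lemma}\label{lem:pair}
If $\norm u=M$ and $\norm w=sM$ with $M>0$ and $0<s\le1$, then
\[
e(u,w)+e(w,u)\le M\cdot F(s)-\frac{5g}3\cdot\frac{3-s}M\,\langle u,w\rangle .
\]
\end{lemma}

\begin{proof}
Both sides scale linearly with $(u,w)$, so we may assume $M=1$. Write $x=\langle u,w\rangle$ and $\lambda=\lambda(s)$. Then $Q(u,w)=s^2+I_1$ and $Q(w,u)=1+I_2$, where
\[
I_1=\frac{(5-2s)^2}{12}+\frac53(s-x),\qquad I_2=\frac{(5s-2)^2}{12}+\frac53(s-x).
\]

For $\psi_1(s^2)$, the minimum in~\eqref{eq:psi} is attained at $a$. Hence $\psi_1(s^2)=as^2+\frac1{4a}-\rho$ and $\psi_1(Q(u,w))\le\psi_1(s^2)+aI_1$. Since $y+\pos{-y}=\pos y$, we obtain
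\begin{equation}\label{eq:far}
e(u,w)\le aI_1+B_1(s)-(\rho-s).
\end{equation}

By~\eqref{eq:lambda}, $\lambda$ is feasible in the definition of $\psi_s$. So $\psi_s(Q(w,u))\le\lambda I_2+y$, where $y=\lambda+\frac1{4\lambda}-\rho s$. If $s\le s_0$, then $\psi_s(1)\ge1-\rho s\ge0$ by~\eqref{eq:majorant}, so $\pos{-\psi_s(1)}=0$. If $s\ge s_0$, then $\lambda=a/s<1/2$ attains the minimum for $\psi_s(1)$, so $\psi_s(1)=y$. In both cases
\begin{equation}\label{eq:near}
e(w,u)\le\lambda I_2+B_2(s)-\pos{\rho s-1}.
\end{equation}

Add~\eqref{eq:far} and~\eqref{eq:near}. The coefficient of $s-x$ in the sum is $\frac53(a+\lambda)$. We have $s-x\ge0$ by the Cauchy--Schwarz inequality, so by~\eqref{eq:lambda} we may raise this coefficient to $\frac53g(3-s)$. The result is $F(s)-\frac53g(3-s)x$.
\end{proof}

\subsection{The One-Variable Inequality}

\begin{lemma}\label{lem:scalar}
$F(s)\le-0.007$ for all $s\in[0,1]$.
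\end{lemma}

\begin{proof}
Direct substitution gives the following values, rounded to four decimals.
\begin{center}
\begin{tabular}{ccccccc}
\toprule
$s$&$\lambda(s)$&$P(s)$&$B_1(s)$&$B_2(s)$&$H(s)$&$F(s)$\\
\midrule
$0$&$0.3834$&$0.4820$&$0$&$1.0355$&$1.5556$&$-0.0381$\\
$9/14$&$0.2644$&$0.6952$&$0$&$0.2098$&$0.9127$&$-0.0077$\\
$1$&$0.1700$&$0.8717$&$0.0850$&$0.0850$&$1.1111$&$-0.0694$\\
\bottomrule
\end{tabular}
\end{center}
On each of the intervals $[0,s_0]$ and $[s_0,1]$, the function $H$ is affine and $B_1$ is convex. The function $B_2$ is also convex on each. Indeed, on the first interval $\lambda$ is affine and positive, and on the second $\lambda+\frac1{4\lambda}=\frac as+\frac s{4a}$.

\smallskip\noindent\textbf{Case 1: $s\le s_0$.}
Here
\[
P''(s)=\frac{2a}3+\frac{50\lambda(s)-20g(5s-2)}{12}-\frac{10g}3 .
\]
This expression decreases in $s$ and exceeds $0.2$ at $s_0$. So $F$ is convex on $[0,s_0]$, and the bound follows from the first two rows of the table.

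\smallskip\noindent\textbf{Case 2: $s\ge s_0$.}
Here
\[
P''(s)=\frac{2a}3+\frac{2a}{3s^3}-\frac{10g}3\ge-0.39 .
\]
So $F(s)-0.2(s-s_0)(1-s)$ is convex, and it agrees with $F$ at both endpoints. Write $s=s_0+t(1-s_0)$ with $t\in[0,1]$. Since $0.2(1-s_0)^2<0.026$, the last two rows of the table give
\[
F(s)\le-0.007(1-t)-0.06\,t+0.026\,t(1-t)\le-0.007 .\qedhere
\]
\end{proof}

\subsection{Summing over All Pairs}

\begin{proof}[Proof of Theorem~\ref{thm:excess}]
For $u,w\in T$, let $M_{uw}$ be the larger of the two lengths and let $s_{uw}M_{uw}$ be the smaller. Then
\[
\int_0^\infty\pos{1-\tau\norm u}\pos{1-\tau\norm w}\,d\tau=\frac{3-s_{uw}}{6M_{uw}} .
\]
Consequently,
\[
\sum_{u,w\in T}\frac{3-s_{uw}}{M_{uw}}\langle u,w\rangle
=6\int_0^\infty\Bigl\lVert\sum_{u\in T}\pos{1-\tau\norm u}u\Bigr\rVert^2d\tau\ge0 .
\]
Summing Lemma~\ref{lem:pair} over all ordered pairs and applying Lemma~\ref{lem:scalar}, we conclude that
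\[
2\sum_{u,w\in T}e(u,w)\le\sum_{u,w\in T}M_{uw}F(s_{uw})\le-0.007\sum_{u,w\in T}M_{uw}.\qedhere
\]
\end{proof}

\end{document}
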